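\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{co}{Corollary}[section]
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\rem}{\par\noindent{\bf Remark:} }
\begin{document}
\title{{\bf Heat flow, limit currents, and a sharp version of Donaldson's theorems}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
In this paper, we prove Donaldson's symplectic hypersurface theorem and Lefschetz pencil theorem with a prescribed limit current. We determine all limits of symplectic hypersurfaces (theorem \ref{soft} and corollary \ref{softco}) and all limits of almost holomorphic hypersurfaces and pencils (theorem \ref{main}). We also show that Donaldson's bound on the angle is optimal (theorem \ref{sharp}).

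Let $(M,\omega,J)$ be a closed connected almost K\"ahler manifold of dimension $2n\geq 4$, with $[\omega]$ integral. For large $k$, Donaldson \cite{D1,D2} constructed symplectic hypersurfaces $X_k$ of degree $k$, that is, dual to $k[\omega]$, and Lefschetz pencils of such hypersurfaces. Their K\"ahler angle $\theta(X_k)$ is $O(k^{-1/2})$, and the currents $\frac1k[X_k]$ converge to $\omega$. (See \cite{MS} for bundles of higher rank.) Ruan \cite{R} gave another construction, based on exponential sums. His hypersurfaces gather along the walls $\Gamma$ of a Voronoi decomposition of small mesh $\epsilon$, and converge to a current $[\beta_\Gamma]$ carried by $\Gamma$. For fixed $\epsilon$, the error term in his construction stays of size $\epsilon$ as $k$ grows.

These two examples raise two questions. Which currents are limits of symplectic hypersurfaces? Which of them remain limits if the angle has to tend to zero? We answer both.

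(1) {\em A current $T$ is a limit of $\frac1k[X_k]$, with $X_k$ symplectic of degree $k$, if and only if $T$ is closed, lies in the class $[\omega]$, and satisfies $T\wedge\omega^{n-1}\geq0$.} The currents $\omega$ and $[\beta_\Gamma]$ are special cases.

(2) {\em One can have in addition $\theta(X_k)\to0$ if and only if $T$ is also positive of type $(1,1)$. In this case there are Lefschetz pencils all of whose fibres have angle tending to zero and converge to $T$, uniformly.} Nothing is assumed about the singularities of $T$.

(3) {\em If $2n\geq10$ and $J$ is generic, every hypersurface of degree $k$ has angle at least $ck^{-1/2}$.} No curvature bound is assumed. The same estimate shows that, for such $J$, hypersurfaces gathering along Ruan's skeleton have angle at least $c\epsilon$.

When $J$ is integrable, the hypersurface part of (2) is contained in Demailly's approximation theorem \cite{De1}; Duval--Sibony \cite{DS} and Guedj \cite{Gu} refined that theorem by controlling supports. When $T$ is smooth and strictly positive, one can apply Donaldson's construction to $T$ itself. The new case is that of a singular or degenerate current and a non-integrable $J$. It rests on a regularization theorem (theorem \ref{reg}): $T$ is a limit of symplectic forms that are compatible with almost complex structures converging uniformly to $J$. The K\"ahler model for this is \cite{De2,BK}. In the non-integrable setting, the closest works we know concern dimension four. In \cite[Appendix C]{TWZZ} currents are regularized with a loss of positivity governed by Lelong numbers. In \cite{O}, mass bounds and kernel estimates for the Hodge Laplacian are used to show that a tamed $J$ admits a compatible form. We work in all dimensions, and Lelong numbers cause no loss.

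The idea is easiest to see in $\mathbb{C}^n$. There $T=\omega-dd^cu$, and the poles of $u$ are removed by a decreasing cutoff $0\leq\chi\leq1$:
\[
\omega-d(\chi(u)d^cu)=(1-\chi)\omega+\chi T+|\chi'|\,du\wedge d^cu\geq0 .
\]
For a general $J$ there is no such potential. The primitive of $T-\omega$ has the form $-d^cu+\beta$, and the cutoff loses an amount $|\chi'||\beta|^2$ of positivity. Crude estimates give $|\beta|=O(1+u)$, which is too weak because $(1+u)^{-2}$ is integrable at infinity. Using $d\omega=0$ and a monotonicity formula, we prove $|\beta|^2=O(1+u)$. Since $(1+u)^{-1}$ is not integrable, this is just enough.

We use Donaldson's transversality theorem as an input. Unlike \cite{D1,R}, we do not claim bounded geometry at a definite scale for our hypersurfaces. In (2) we prove convergence of currents, not of supports.

\medskip\noindent{\bf Convention of notations:} $g=\omega(\cdot,J\cdot)$, and $J$ acts on 1-forms by $J\xi=-\xi\circ J$. We write $d^c=Jd$ on functions and $\Lambda S=\langle S,\omega\rangle$ on 2-forms. $S^+$ and $S^-$ are the $J$-invariant and anti-invariant parts of $S$. A \textsf{hypersurface} is a non-empty closed oriented embedded submanifold of real codimension 2. Currents are forms with distribution coefficients, and $\int_M[X]\wedge\psi=\int_X\psi$. $B_r(X)$ is the $r$-neighborhood of $X$. $C$ and $c$ are positive constants that may change from line to line.

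\section{Almost positive forms}
Let $(\xi,\zeta)$ be an oriented orthonormal basis of the conormal plane of a hypersurface $X$ at $x$. The \textsf{angle} $\theta(x)\in[0,\pi]$ is defined by $\cos\theta(x)=\langle J\xi,\zeta\rangle$, and $\theta(X)$ is its supremum. (For a singular fibre of a pencil we take the supremum over smooth points.) We have
\begin{equation}\label{angle}
\frac{\omega^{n-1}|_X}{(n-1)!}=\cos\theta(x)\,d\Vol_X,\qquad |\xi\wedge\zeta-\xi\wedge J\xi|\leq\theta(x).
\end{equation}
Thus $X$ is symplectic, with its symplectic orientation, exactly when $\theta(X)<\pi/2$.

A \textsf{positive $(1,1)$-current} is a current $T=\tau\sigma$, where $\sigma=\Lambda T$ is a positive measure and $\tau$ is a measurable field of $J$-invariant 2-forms with $\tau(v,Jv)\geq0$ and $\Lambda\tau=1$. At each point
\begin{equation}\label{tau}
\tau=\sum_{j=1}^n\xi_j\wedge J\xi_j\ \mbox{ with }\sum|\xi_j|^2=1,\qquad |\tau(v,w)|\leq\tau(v,Jv)^{1/2}|w| .
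\end{equation}

\begin{prop}\label{nec}
Suppose that $\theta(X_j)\to0$, that $c_j>0$, and that $c_j\Vol(X_j)$ is bounded. If $c_j[X_j]\to T$, then $T$ is a closed positive $(1,1)$-current and $\Lambda T=\lim c_j\,d\Vol_{X_j}$.
\end{prop}
\pf By (\ref{angle}), the closed current $c_j[X_j]$ differs from a positive $(1,1)$-current with trace $c_j\,d\Vol_{X_j}$ by a current of mass $O(\theta(X_j))$. \qed

\begin{lm}\label{stat}
If $T=\tau\sigma$ is a closed positive $(1,1)$-current, then for every smooth 1-form $\xi$,
\[
\int\langle\tau,d\xi\rangle\,d\sigma=\int d^*(J\xi)\,d\sigma .
\]
\end{lm}
\pf For an invariant 2-form $S$ and any 2-form $S'$,
\[
S\wedge S'\wedge\omega^{n-2}/(n-2)!=(\Lambda S\,\Lambda S'-\langle S,S'\rangle)\,d\Vol .
\]
Since $*J\xi=-\xi\wedge\omega^{n-1}/(n-1)!$ and $d\omega=0$, we also have $\Lambda d\xi=d^*(J\xi)$. Now use $\int T\wedge d\xi\wedge\omega^{n-2}=0$. \qed

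For $0<\epsilon\leq1$ and a real 2-form $S$, define a quadratic form on $TM\oplus TM$ by
\[
Q_\epsilon(S)(v,w)=(1+\epsilon)\big(S(v,Jv)+S(w,Jw)\big)-2S(v,w).
\]
It is linear in $S$. We write $Q_\epsilon(S)\geq\lambda$ for $Q_\epsilon(S)(v,w)\geq\lambda(|v|^2+|w|^2)$. We call $S$ \textsf{$\epsilon$-positive} if $Q_\epsilon(S)$ is positive definite. The next lemma needs no bound on the ratios of the eigenvalues of $S$, which will be very large.

\begin{lm}\label{polar}
A smooth $\epsilon$-positive form $\Omega$ is non-degenerate, and is compatible with a smooth almost complex structure $J_\Omega$ such that $|J_\Omega-J|\leq2\sqrt{n\epsilon}$.
\end{lm}
\pf Taking $w=0$ gives $\Omega(v,Jv)>0$ for $v\neq0$, so $\Omega$ is non-degenerate. Write $\Omega=g(A\cdot,\cdot)$, $P=(-A^2)^{1/2}$ and $J_\Omega=AP^{-1}$. Then $J_\Omega$ is a smooth $g$-orthogonal almost complex structure, commuting with $P$ and compatible with $\Omega$. Let $Pv=\lambda v$, $|v|=1$ and $w=J_\Omega v$. Then
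\[
\Omega(v,w)=\lambda,\qquad\Omega(v,Jv)=\Omega(w,Jw)=\lambda\,g(Jv,w).
\]
Hence $g(Jv,w)\geq1/(1+\epsilon)$, so $|Jv-J_\Omega v|^2\leq2\epsilon$. Sum over an orthonormal eigenbasis of $P$. \qed

\begin{lm}\label{Q}
We have $Q_\epsilon(\omega)\geq\epsilon$ and $Q_\epsilon(S)\geq-C|S|$. For real covectors $\xi,\zeta$,
\[
Q_\epsilon\big(\xi\wedge(J\xi+\zeta)\big)\geq-C|\zeta|^2/\epsilon .
\]
Here $C$ is an absolute constant. In particular the last bound does not depend on $\xi$.
\end{lm}
\pf The first two statements are immediate. Put $p^2=\xi(v)^2+\xi(Jv)^2+\xi(w)^2+\xi(Jw)^2$ and $q^2=|v|^2+|w|^2$. The form $S=\xi\wedge J\xi$ satisfies $S(v,Jv)+S(w,Jw)=p^2$ and $2S(v,w)\leq p^2$. Therefore
\[
Q_\epsilon\big(\xi\wedge(J\xi+\zeta)\big)(v,w)\geq\epsilon p^2-Cp\,|\zeta|\,q ,
\]
and we minimize over $p$. \qed

\section{Heat flow of positive currents}
In this section $T=\tau\sigma$ is a closed positive $(1,1)$-current. Let $\Delta=dd^*+d^*d$ and
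\[
T_t=e^{-t\Delta}T,\qquad f_t=e^{-t\Delta}\sigma\geq0,\qquad m_t=tf_t .
\]
The form $T_t$ is smooth, closed and cohomologous to $T$. The function $m_t$ plays the role of the Lelong number at scale $\sqrt t$.

Fix $x\in M$. All estimates below are uniform in $x$. Put $r={\rm Dist}(x,\cdot)$, $\rho=r^2/2$ and $G_t=(4\pi t)^{-n}e^{-r^2/4t}$. Let $B$ be the ball about $x$ of radius half the injectivity radius. For a unit $p$-covector $\xi$ at $x$, let $\tilde\xi$ be its extension to $B$ by radial parallel transport. Define the $p$-form $K_t^\xi$ by $\langle(e^{-t\Delta}S)(x),\xi\rangle=\int\langle S,K^\xi_t\rangle$. The heat kernel expansion \cite[Theorems 2.26 and 2.30]{BGV} gives, for $0<t\leq2$,
\begin{equation}\label{kernel}
K_t^\xi=G_t\,(a\tilde\xi+t\,w_t^\xi)+E_t^\xi,\qquad |w_t^\xi|_{C^2}\leq C,\quad|E_t^\xi|_{C^2}\leq Ct .
\end{equation}
Here $a\geq0$ is a smooth function, the same for all $p$ and $\xi$, with $a(x)=1$. Both $a$ and $w_t^\xi$ are supported in $B$. We write $K_t$ for the scalar kernel. Since $G_t\leq C(K_t+1)$ and $r^jG_t\leq Ct^{j/2}G_{2t}$,
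\begin{equation}\label{moment}
\int r^jG_t\,d\sigma\leq Ct^{j/2-1}(m_{2t}(x)+t)\qquad(j=0,1,2;\ t\leq1).
\end{equation}
The radial part of $T$ is measured by
\[
e_t(x)=\int aG_t\,\tau(\nabla\rho,J\nabla\rho)\,d\sigma\geq0 .
\]
The next proposition is a parabolic form of Lelong's monotonicity formula. See \cite{N} for the parabolic formula on K\"ahler manifolds and \cite{H} for Lelong numbers on almost complex manifolds.

\begin{prop}\label{mono}
We have $m_t\leq C$ for $t\leq2$, and $\sigma(B_s(x))\leq Cs^{2n-2}$ for all $s$. Furthermore,
\[
\int_0^1e_t\,\frac{dt}t\leq C,\qquad m_s\leq m_t+C\sqrt t\quad\mbox{for }s\leq t\leq1 .
\]
\end{prop}
\pf On $B$ we have $dG_t=-G_t\,d\rho/2t$ and $dd^c\rho=2\omega+O(r)$. So (\ref{kernel}) gives
\[
dd^cK_t=\frac{aG_t}{4t^2}\,d\rho\wedge d^c\rho-\frac{K_t}t\,\omega+O\big(G_t(1+r/t)+1\big).
\]
By lemma \ref{stat}, $\int\langle\tau,dd^cK_t\rangle\,d\sigma=-\int\Delta K_t\,d\sigma=\partial_tf_t(x)$. With (\ref{moment}), this yields
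\begin{equation}\label{dm}
\partial_tm_t=\frac{e_t}{4t}+O\big(t^{-1/2}(m_{2t}+1)\big).
\end{equation}
Let $\bar m(t)=\sup_{t\leq s\leq2}m_s(x)$. Integrating (\ref{dm}) and using $e_t\geq0$, we get $\bar m(t)\leq\bar m(t_0)+C\sqrt{t_0}\,(\bar m(t)+1)$ for $t\leq t_0\leq1$. A small fixed $t_0$ gives $m_t\leq C$. The bound on $\sigma(B_s(x))$ follows from (\ref{moment}) with $j=0$ and $t=s^2$. The error in (\ref{dm}) is now $O(t^{-1/2})$, and integrating again gives the last two statements. \qed

\begin{prop}\label{loss}
For $t\leq1$, $Q_\epsilon(T_t)\geq-C(m_{2t}+t)/\epsilon$.
\end{prop}
\pf Let $P_y$ be parallel transport from $y\in B$ to $x$. By (\ref{kernel}) and (\ref{moment}),
\[
T_t(x)=\int aG_t\,P_y\tau(y)\,d\sigma(y)+O(m_{2t}+t).
\]
Since $P_yJ-JP_y=O(r)$, (\ref{tau}) shows that $P_y\tau(y)$ is a sum of $n$ forms $\xi\wedge(J\xi+\zeta)$ with $|\zeta|\leq Cr$. By lemma \ref{Q}, $Q_\epsilon(P_y\tau(y))\geq-Cr^2/\epsilon$. Now use (\ref{moment}) with $j=2$. \qed

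On a K\"ahler manifold $d^*T_t+d^cf_t=0$. The key estimate is that in general the defect in this identity is controlled by the radial part of $T$.

\begin{prop}\label{key}
For $t\leq1$, $\displaystyle|d^*T_t+d^cf_t|\leq\frac Ct\,(m_{2t}+t)^{1/2}e_t^{1/2}+\frac C{\sqrt t}$.
\end{prop}
\pf Let $\xi$ be a unit covector at $x$. The heat flow commutes with $d$ and $d^*$, so
\[
\langle d^*T_t,\xi\rangle=\int\langle\tau,dK_t^\xi\rangle\,d\sigma,\qquad
\langle d^cf_t,\xi\rangle=-\langle df_t,J\xi\rangle=-\int d^*K_t^{J\xi}\,d\sigma .
\]
Applying lemma \ref{stat} to the form $JK_t^{J\xi}$, we obtain
\begin{equation}\label{defect}
\langle d^*T_t+d^cf_t,\xi\rangle=\int\big\langle\tau,\,d(K_t^\xi+JK_t^{J\xi})\big\rangle\,d\sigma .
\end{equation}
Put $\zeta=\tilde\xi+J\widetilde{J\xi}$. Then $\zeta(x)=0$, so $\zeta=O(r)$. By (\ref{kernel}),
\[
d(K_t^\xi+JK_t^{J\xi})=-\frac{aG_t}{2t}\,d\rho\wedge\zeta+aG_t\,d\zeta+O\big(G_t(r+t)+t\big).
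\]
Let $z$ be the vector dual to $J\xi$. At $x$, the covector $\nabla_v\zeta$ is dual to $(\nabla_vJ)z$. Since $d\omega=0$, at $x$ we have
\[
d\zeta(v,w)=(\nabla_v\omega)(z,w)-(\nabla_w\omega)(z,v)=(\nabla_z\omega)(v,w).
\]
This form is anti-invariant, because $\nabla_zJ$ anticommutes with $J$. Hence $(d\zeta)^+=O(r)$, and so $\langle\tau,d\zeta\rangle=O(r)$. By (\ref{tau}), the absolute value of (\ref{defect}) is therefore at most
\[
\frac Ct\int aG_t\,r\,\tau(\nabla\rho,J\nabla\rho)^{1/2}\,d\sigma+C\int G_t(r+t)\,d\sigma+Ct .
\]
Apply Cauchy--Schwarz and (\ref{moment}) to the first term. The other terms are $O(t^{-1/2})$ by (\ref{moment}) and proposition \ref{mono}. \qed

\begin{theorem}\label{reg}
Let $T$ be a closed positive $(1,1)$-current in the class $[\omega]$. For every $\epsilon\in(0,1]$ there is a smooth closed $\epsilon$-positive form $\Omega$ such that $T-\Omega=d\gamma$ with $\|\gamma\|_{L^1}<\epsilon$. In particular, $\Omega$ is symplectic and is compatible with an almost complex structure $J_\Omega$ satisfying $|J_\Omega-J|\leq2\sqrt{n\epsilon}$.
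\end{theorem}
\pf Write $T_1=\omega+d\alpha_1$ with $\alpha_1$ smooth. For $0<\delta<1/4$ put
\[
\alpha_\delta=\alpha_1+\int_\delta^1d^*T_t\,dt,\qquad u_\delta=\int_\delta^1f_t\,dt=\int_\delta^1m_t\,\frac{dt}t,\qquad\beta_\delta=\alpha_\delta+d^cu_\delta .
\]
Since $\partial_tT_t=-dd^*T_t$, we have $T_\delta=\omega+d\alpha_\delta$. Propositions \ref{key} and \ref{mono} give
\begin{equation}\label{beta}
|\beta_\delta|^2\leq C+C\int_\delta^1(m_{2t}+t)\frac{dt}t\cdot\int_0^1e_t\,\frac{dt}t\leq C(1+u_\delta),
\end{equation}
with $C$ independent of $\delta$. Proposition \ref{mono}, used for $2\delta\leq t\leq\sqrt\delta$, also gives
\begin{equation}\label{small}
m_{2\delta}\leq C\delta^{1/4}+u_\delta/|\log(2\sqrt\delta)| .
\end{equation}

By (\ref{kernel}), $|dK_t^\xi|\leq Ct^{-1/2}G_{2t}+C$. Integrating in $x$ gives $\|d^*T_t\|_{L^1}\leq Ct^{-1/2}$. So $\alpha_\delta$ converges in $L^1$ to a form $\alpha_0$ with $T=\omega+d\alpha_0$. Moreover all $|\alpha_\delta|$ are bounded by the integrable function $W=|\alpha_1|+\int_0^1|d^*T_t|\,dt$, and all $u_\delta$ by the integrable function $u_0=\int_0^1f_t\,dt$. Choose $b\in(0,1)$ small and $R_1$ large, so that
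\begin{equation}\label{tail}
b\int_MW+\int_{\{u_0>R_1\}}W<\epsilon/2 .
\end{equation}

Let $\kappa>0$. As $\int^\infty ds/(1+s)$ diverges, there are a number $R_2$ and a smooth non-increasing function $\chi$ such that
\[
\chi=1-b\ \mbox{ on }[0,R_1],\qquad\chi=0\ \mbox{ on }[R_2,\infty),\qquad|\chi'(s)|\leq\frac\kappa{1+s}.
\]
Define the smooth closed form
\[
\Omega=\omega+d\big(\chi(u_\delta)\alpha_\delta\big)=(1-\chi)\,\omega+\chi\,T_\delta+|\chi'|\,du_\delta\wedge(Jdu_\delta-\beta_\delta).
\]
Apply lemma \ref{Q} to the last term, with $\xi=|\chi'|^{1/2}du_\delta$ and $\zeta=-|\chi'|^{1/2}\beta_\delta$. By (\ref{beta}), $|\zeta|^2\leq C\kappa$. Together with proposition \ref{loss}, this gives
\[
Q_\epsilon(\Omega)\geq b\epsilon-\frac C\epsilon\big(\chi(u_\delta)(m_{2\delta}+\delta)+\kappa\big).
\]
Fix $\kappa$ with $C\kappa<b\epsilon^2/2$. This fixes $\chi$ and $R_2$. By (\ref{small}), $\chi(u_\delta)m_{2\delta}\to0$ uniformly as $\delta\to0$. Hence $\Omega$ is $\epsilon$-positive for small $\delta$.

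Finally $T-\Omega=d\gamma$, where $\gamma=(\alpha_0-\alpha_\delta)+(1-\chi(u_\delta))\alpha_\delta$. By (\ref{tail}), $\|\gamma\|_{L^1}<\epsilon$ for small $\delta$. The last statement is lemma \ref{polar}. \qed

\rem The integrality of $[\omega]$ was not used in this section.

\section{Donaldson's two theorems with prescribed limit}
\stepcounter{subsection}
{\bf \S\thesubsection\ The symplectic hypersurface theorem:} We first put no condition on the angle. It turns out that a single isotopy class then suffices to reach every possible limit.

Let $V$ be $M$, or a connected compact domain in $M$ with smooth boundary. Let $X$ be a connected symplectic hypersurface in the interior $V^\circ$. Let $\mathcal O$ be the set of hypersurfaces isotopic to $X$ through symplectic hypersurfaces in $V^\circ$. Fix $l\geq n+4$, and let $\mathcal H$ be the Sobolev space $H^l$ of $(2n-2)$-forms on $V$, so that $\mathcal H\subset C^3$. We regard $\mathcal O$ as a subset of the dual $\mathcal H^*$, with norm closure $\overline{\mathcal O}$. For $\psi\in\mathcal H$ there is a unique 1-form $\xi=\xi_\psi$ with
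\[
d\psi=\xi\wedge\omega^{n-1}.
\]
Let $\mathcal E=\{\psi\in\mathcal H:d\xi_\psi=0\}$.

Most of our isotopies replace a piece of a hypersurface $Y\in\mathcal O$ by a graph. Over a ball $U\subset Y$, the symplectic neighborhood theorem gives a neighborhood $U\times D$, where $D$ is a small disc, on which $\omega=\omega_Y+dq\wedge dp$ and $Y=\{q=p=0\}$. Let $z$ be a Darboux coordinate on $U$. Prolong the $q$-axis to an embedded arc or loop $\gamma$ that does not meet $Y$ again. By the isotropic neighborhood theorem, the coordinates $(q,p,z)$ extend to a thin tube about $\gamma$, with $q\in\mathbb R/\mathbb Z$ in the case of a loop. For a function $h$ with small support (and with values in the range of $q$, for an arc), we can then replace the disc $\{q=p=0\}$ by
\begin{equation}\label{graph}
\{p=0,\ q=h(z)\}.
\end{equation}
The induced form is unchanged, and scaling $h$ shows that the result lies in $\mathcal O$. Since $Y$ has codimension 2 and $2n\geq4$, such arcs reach every point of $V^\circ\setminus Y$, and such loops represent every class in $H_1(V;\mathbb Z)$.

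The first lemma uses the symplectic twisting of Gromov \cite[\S3.4.2]{G}, \cite{EM}.

\begin{lm}\label{measure}
Let $\mu$ be a positive measure with compact support in $V^\circ$ and total mass $\int_X\omega^{n-1}$. For $\epsilon>0$ there is $Y\in\mathcal O$ such that $|\int h\,d\mu-\int_Yh\,\omega^{n-1}|\leq\epsilon|h|_{C^1}$ for all functions $h$.
\end{lm}
\pf We may assume that $\mu$ is supported on finitely many points outside $X$. Using (\ref{graph}) along disjoint arcs, we move $X$ so that it contains these points. Approximate $\mu$ by a smooth positive volume form $\nu$ on $X$ with the same mass. By Moser's theorem there is an isotopy $\phi_s$ of $X$ with $\phi_1^*\omega_X^{n-1}=\nu$. Put $\omega_s=\phi_s^*\omega_X$. It suffices to deform the inclusion of $X$, through symplectic embeddings, to a $C^0$-close embedding that induces $\omega_1$.

Write $\omega_s=\omega_0+d\lambda_s$ with $\lambda_s$ smooth in $s$, and subdivide $[0,1]$ finely. By a fixed partition of unity, each increment of $\lambda_s$ is a sum of a fixed number of terms $h_1\,dh_2$. Here $h_1$ and $h_2$ are supported in a coordinate ball, $h_2$ belongs to a fixed finite list, and $h_1$ is $C^1$-small. All intermediate forms are close to some $\omega_s$, hence symplectic. So it is enough to add one term $dh_1\wedge dh_2$ to the induced form by an arbitrarily $C^0$-small isotopy.

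Suppose $|h_1|,|h_2|\leq R$. For large $\lambda$, the map
\[
\iota(x_1,x_2)=\sqrt{2(x_1+2R)/\lambda}\;e^{i\lambda x_2}-\sqrt{4R/\lambda}
\]
is an area preserving immersion of $[-R,R]^2$ into an arbitrarily small disc, with $\iota(0)=0$. The graphs $q+ip=\iota(th_1,th_2)$, $0\leq t\leq1$, are embedded, and they add $t^2\,dh_1\wedge dh_2$ to the induced form. \qed

\begin{lm}\label{loop}
For $Y\in\mathcal O$, $A\in H_1(V;\mathbb R)$ and $\epsilon>0$, there is $Y'\in\mathcal O$ such that
\[
\Big|\int_{Y'}\psi-\int_Y\psi-\langle[\xi_\psi],A\rangle\Big|\leq\epsilon\|\psi\|\qquad\mbox{for all }\psi\in\mathcal E .
\]
\end{lm}
\pf By iteration we may assume that $A=\lambda[\gamma]$, with $\lambda\in\mathbb R$ and $\gamma$ a loop as above. Let $Y'$ be given by (\ref{graph}). On $\{p=0\}$ the form $\omega$ involves only $z$. So Stokes' theorem gives
\[
\int_{Y'}\psi-\int_Y\psi=\int_Y\Big(\int_0^{h(z)}\xi(\partial_q)\,dq\Big)\omega^{n-1}.
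\]
As $\xi$ is closed, the inner integral is $h(z)\int_\gamma\xi+O(|\xi|_{C^0})$, with a constant independent of $h$. It vanishes where $h=0$. Choose $h$ with very small support and $\int_Yh\,\omega^{n-1}=\lambda$. \qed

\begin{lm}\label{spiral}
$\overline{\mathcal O}$ is invariant under translation by any element of $\mathcal H^*$ that vanishes on $\mathcal E$.
\end{lm}
\pf For $x\in V^\circ$ and a symplectic subspace $P\subset T_xM$ of codimension 2, define $\ell_{x,P}\in\mathcal H^*$ by
\[
(d\xi_\psi\wedge\omega^{n-2})|_P=\ell_{x,P}(\psi)\,\omega^{n-1}|_P .
\]
It depends continuously on $(x,P)$. If all $\ell_{x,P}$ vanish on $\psi$, then $d\xi\wedge\omega^{n-2}=0$, and so $d\xi=0$. Thus the closed span of the $\ell_{x,P}$ is the annihilator of $\mathcal E$. It suffices to show that $[Y]+\lambda\ell_{x,P}\in\overline{\mathcal O}$ for $Y\in\mathcal O$, $\lambda\in\mathbb R$ and $x\notin Y$.

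Take an arc from $Y$ through $x=(1,0,0)$, and use (\ref{graph}) with the function $h(z/\delta)$, where $0\leq h\leq h(0)=1$. The new hypersurface contains $x$, and the current changes by mass $O(\delta^{2n-3})$. Next take a compactly supported Hamiltonian diffeomorphism of a Darboux ball that fixes $x$ and sends the tangent space to $P$. After conjugation by a dilation it is supported in a ball of radius $\delta'$, with derivative bounded independently of $\delta'$. It then changes the current by mass $O(\delta'^{\,2n-2})$. We may therefore assume that $x\in Y$ and $T_xY=P$.

Let $h$ be any function on $Y$ supported near $x$, and let $Y_\delta$ be the graph
\[
q+ip=\delta\,(e^{ih/\delta^2}-1).
\]
The form $dq\wedge dp$ vanishes on this graph, so $Y_\delta\in\mathcal O$ for small $\delta$. Write
\[
\psi=\psi_0+dq\wedge\psi_1+dp\wedge\psi_2+dq\wedge dp\wedge\psi_3,
\]
where the $\psi_j$ contain neither $dq$ nor $dp$. Expand $\psi_1$ and $\psi_2$ to first order in $(q,p)$. The remainders contribute $O(\delta)$ to $\int_{Y_\delta}\psi$, because $q,p=O(\delta)$ and $dq,dp=O(1/\delta)$. On the graph, each of
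\[
dq,\quad dp,\quad q\,dq,\quad p\,dp,\quad q\,dp-\tfrac12dh,\quad p\,dq+\tfrac12dh
\]
is the differential of a compactly supported function of size $O(\delta)$. Integrating by parts,
\[
\int_{Y_\delta}\psi-\int_Y\psi=\frac12\int_Ydh\wedge(\partial_q\psi_2-\partial_p\psi_1)+O(\delta|\psi|_{C^2}).
\]
The $dq\wedge dp$ part of $d\psi=\xi\wedge\omega^{n-1}$ says that $\partial_q\psi_2-\partial_p\psi_1+d\psi_3=(n-1)\xi\wedge\omega^{n-2}$ on $Y$. Hence $[Y_\delta]-[Y]$ converges in $\mathcal H^*$ to the functional
\[
\psi\mapsto-\frac{n-1}2\int_Yh\,d\xi\wedge\omega^{n-2}.
\]
Letting $h$ tend to a suitable multiple of the Dirac mass at $x$, we get $\lambda\ell_{x,P}$. \qed

\begin{theorem}\label{soft}
Let $T=[X]+d\alpha$, where the current $\alpha$ has compact support in $V^\circ$ and is continuous on $H^{l-1}$. If $T\wedge\omega^{n-1}\geq0$, then $T$ is a limit in $\mathcal H^*$ of symplectic hypersurfaces that are isotopic to $X$ through symplectic hypersurfaces in $V^\circ$.
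\end{theorem}
\pf Let $Y$ be given by lemma \ref{measure} for $\mu=T\wedge\omega^{n-1}$. Fix a space of smooth closed 1-forms that maps isomorphically onto $H^1(V;\mathbb R)$. For $\psi\in\mathcal E$, write $\xi_\psi=\xi_0+dh$, with $\xi_0$ in this space and $|h|_{C^1}\leq C\|\psi\|$.

The value of $T-[Y]$ on $h\,\omega^{n-1}$ is $O(\epsilon\|\psi\|)$. Since $T-[Y]$ is exact, its value on $\psi-h\,\omega^{n-1}$ depends only on $d(\psi-h\,\omega^{n-1})=\xi_0\wedge\omega^{n-1}$. So this value is $\langle[\xi_\psi],A\rangle$ for some $A\in H_1(V;\mathbb R)$ independent of $\psi$. Lemma \ref{loop} now gives $Y'\in\mathcal O$ such that $T-[Y']$ has norm $O(\epsilon)$ on $\mathcal E$. Thus $T-[Y']$ is within $O(\epsilon)$ of the annihilator of $\mathcal E$. By lemma \ref{spiral}, $T$ is within $O(\epsilon)$ of $\overline{\mathcal O}$. \qed

\begin{co}\label{softco}
A current $T$ is the limit of $\frac1k[X_k]$ for some symplectic hypersurfaces $X_k$ of degree $k\to\infty$ if and only if $dT=0$, $[T]=[\omega]$ and $T\wedge\omega^{n-1}\geq0$.
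\end{co}
\pf The three conditions pass to weak limits. Conversely, for large $k$ let $X_k'$ be a connected symplectic hypersurface of degree $k$ \cite{D1}. The current $k\omega-[X_k']$ has an $L^1$ primitive. So theorem \ref{soft} applies to $kT$ and $X'_k$, with $V=M$ and with $l$ independent of $k$. Choose $X_k$ with $\|[X_k]-kT\|\leq1$. \qed

\rem The theorem is compatible with the localization in \cite{R}. Let $V$ be a neighborhood of the skeleton $\Gamma$, obtained by removing an open ball from each cell. Then $H_{2n-2}(V)\to H_{2n-2}(M)$ is injective. Starting from Ruan's hypersurfaces in $V^\circ$, or any others that are connected and of degree $k$, we see that every $T$ as in the corollary with support in $\Gamma$ is a limit of hypersurfaces contained in $V$, provided the starting hypersurfaces are connected.

\medskip
\stepcounter{subsection}
\noindent{\bf \S\thesubsection\ The almost holomorphic Lefschetz pencil theorem:} We first recall Donaldson's result in the form we need. Let $\Omega$ be a symplectic form in the class $[\omega]$, and $J'$ a compatible almost complex structure. Let $L$ be a Hermitian line bundle with a connection of curvature $-2\pi i\Omega$. We use the metric $g_k=k\Omega(\cdot,J'\cdot)$. A section is \textsf{$\eta$-transverse} if, wherever its norm is less than $\eta$, its derivative has a right inverse of norm at most $1/\eta$.

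By \cite{D2} (see also \cite[\S\S1--3]{A}, where the final local perturbation is described), there are $C,\eta>0$ and, for all large $k$, a pair $s=(s_0,s_1)$ of sections of $L^k$ with the following properties, where $F=s_1/s_0$.
\begin{itemize}
\item[(D1)] $|\nabla^js|\leq C$ for $j\leq3$, and $|\nabla^j\bar\partial s|\leq Ck^{-1/2}$ for $j\leq2$.
\item[(D2)] $s_0$ and $s$ are $\eta$-transverse, and $\partial F$ is $\eta$-transverse on $\{s_0\neq0\}$.
\item[(D3)] $\bar\partial F=0$ wherever $\partial F=0$, and $s$ defines a Lefschetz pencil. That is, in approximately holomorphic charts it has the model $z_2/z_1$ at base points and $z_1^2+\cdots+z_n^2+{\rm const}$ at critical points.
\end{itemize}
For a unit vector $t=(t_0,t_1)\in\mathbb C^2$, put $s^t=t_0s_0+t_1s_1$ and $X_{k,t}=\{s^t=0\}$. The following estimates are proved in \cite{D1} for one uniformly transverse section. We need them for all fibres, including singular and nearly singular ones.

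\begin{prop}\label{fibres}
Uniformly in $t$, the angle of $X_{k,t}$ with respect to $(\Omega,J')$ is $O(k^{-1/2})$. Moreover $\frac1k[X_{k,t}]-\Omega=d\gamma_{k,t}$, where $\|\gamma_{k,t}\|_{L^1}=O(k^{-1/2})$ in the fixed metric $g$.
\end{prop}
\pf We use the metric $g_k$, and small constants $\eta_1,\eta_2,\ldots$ independent of $k$ and $t$. Let $x\in X_{k,t}$. If $|s(x)|<\eta$, then $|\nabla s^t(x)|\geq\eta$. If $|s(x)|\geq\eta$ and $|s_0(x)|<\eta_1$, then $|t_1|=|s_0(x)|/|s(x)|$ is small, and $|\nabla s^t(x)|\geq\eta/2$.

Suppose that $|s_0(x)|\geq\eta_1$. On a ball of fixed radius about $x$, the function $F$ satisfies the bounds (D1), and
\[
s^t=t_1s_0\,(F-F(x)),\qquad|t_1s_0|\geq c .
\]
If $|\partial F(x)|\geq\eta_2$, then again $|\nabla s^t(x)|\geq c$. In all these cases the angle at $x$ is $O(k^{-1/2})$ by (D1). There remains the case $|\partial F(x)|<\eta_2$. By (D2) and the inverse function theorem, $\partial F$ then has a zero within distance $C|\partial F(x)|$ of $x$. By (D3) and (D1), $|\bar\partial F(x)|\leq Ck^{-1/2}|\partial F(x)|$. This proves the first statement.

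Let $h$ be the function that represents $s^t$ in normal coordinates and the radial trivialization at $x$. We claim that for every real $\vartheta$, the function $h_\vartheta={\rm Im}(e^{-i\vartheta}h)$ satisfies
\begin{equation}\label{jet}
|Dh_\vartheta(x)|+|D^2h_\vartheta(x)|\geq\eta_3 .
\end{equation}
Except in the last case above, $Dh(x)$ is nearly complex linear and bounded below, which gives (\ref{jet}). In the last case, $D^2h(x)=t_1s_0\nabla\partial F+O(\eta_2+k^{-1/2})$. The main term is nearly complex linear in its second argument and is bounded below by (D2). So (\ref{jet}) holds if $\eta_2$ is small.

After decreasing $\eta_3$, (\ref{jet}) holds at every point $x$ with $|s^t(x)|<\eta_4$. Indeed, if $|s(x)|<\eta$, it follows directly from (D2). Otherwise $t$ is within $C\eta_4/\eta$ of a unit vector $t'$ with $x\in X_{k,t'}$.

We deduce that, for every $x\in M$ and all $\delta$ below a fixed constant,
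\begin{equation}\label{arg}
\int_{B_\delta(x)}|d\arg h|\leq C\delta^{2n-1}.
\end{equation}
This is clear if $|s^t(x)|\geq\eta_4$. Otherwise fix $\vartheta$. By (\ref{jet}) and the $C^3$ bound, there are $j\in\{1,2\}$ and a cone of directions $v$ of fixed aperture such that $\partial_v^jh_\vartheta\neq0$ on $B_\delta(x)$. A line in such a direction meets $\{h_\vartheta=0\}\cap B_\delta(x)$ at most twice. Projecting along $2n$ uniformly independent directions in the cone, we see that the smooth part of this set has volume at most $C\delta^{2n-1}$. The coarea formula for $\arg h$ gives (\ref{arg}).

So $A={\rm Im}(\nabla s^t/s^t)$ is integrable. Away from the finitely many singular points of the fibre, $dA=2\pi([X_{k,t}]-k\Omega)$ as currents. A cutoff at distance $\delta$ from these points causes an error that tends to 0 with $\delta$, by (\ref{arg}) and the local model. Hence the identity holds on $M$. Covering $M$ by $O(k^n)$ balls, we find that the $L^1$ norm of $A$ is $O(k^n)$ for $g_k$, and so $O(k^{1/2})$ for $g$. Take $\gamma_{k,t}=A/2\pi k$. \qed

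\begin{theorem}\label{main}
For a current $T$ of degree 2 on $(M,\omega,J)$, the following are equivalent.

(a) $T$ is a closed positive $(1,1)$-current in the class $[\omega]$.

(b) For all large $k$ there is a smooth symplectic hypersurface $X_k$ of degree $k$, such that $\theta(X_k)\to0$ and $\frac1k[X_k]\to T$.

(c) For all large $k$ there is a symplectic Lefschetz pencil $\{X_{k,t}\}$ of degree $k$ on $(M,\omega)$, and there are numbers $\epsilon_k\to0$, such that for every $t$ and every smooth $(2n-2)$-form $\psi$,
\[
\theta(X_{k,t})\leq\epsilon_k,\qquad\Big|\frac1k\int_{X_{k,t}}\psi-\int_MT\wedge\psi\Big|\leq\epsilon_k|d\psi|_{C^0}.
\]
\end{theorem}
\pf A smooth fibre in (c) gives (b). In (b), $\Vol(X_k)=O(k)$ by (\ref{angle}), so proposition \ref{nec} gives (a).

Assume (a). Theorem \ref{reg} gives symplectic forms $\Omega_j$ in the class $[\omega]$, with compatible $J_j$, such that $|J_j-J|\leq1/j$ and $T-\Omega_j=d\gamma_j$ with $\|\gamma_j\|_{L^1}\leq1/j$. Fix $j$ and consider Donaldson's pencils for $(\Omega_j,J_j)$. As $k\to\infty$, the tangent spaces of their fibres approach $J_j$-complex subspaces, uniformly and with the complex orientation, by proposition \ref{fibres}. The same holds for the base locus, by (D1) and (D2). So there is $k_j$ such that, for $k\geq k_j$, both estimates in (c) hold with $C/j$ in place of $\epsilon_k$. Here $C$ does not depend on $j$.

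For large $j$ and $k\geq k_j$, the fibres and the base locus are therefore symplectic for $\omega$. After increasing $k_j$, the complex structures of the charts in (D3) are $O(1/j)$-close to $J$ at their centers, hence tamed by $\omega$. Take the $k_j$ increasing, and use the pencil of $(\Omega_j,J_j)$ for $k_j\leq k<k_{j+1}$. \qed

\section{The optimal angle}
A generic almost complex structure has no holomorphic submanifolds of complex dimension between 2 and $n-1$ \cite{K}. In this section we prove a sharp quantitative statement of this kind for hypersurfaces.

For a $(1,0)$-form $\xi$, put $N\xi=(d\xi)^{0,2}$. This is the Nijenhuis tensor. Let $Z_J$ be the closed set of points at which $\bar\xi\wedge N\xi=0$ for some non-zero $(1,0)$-covector $\xi$. We call $J$ \textsf{non-degenerate} if $Z_J$ has zero $(2n-2)$-dimensional Hausdorff measure.

\begin{prop}\label{generic}
If $n\geq5$, the non-degenerate $J$ form a residual set among the smooth almost complex structures compatible with $\omega$.
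\end{prop}
\pf Take Darboux coordinates in which $J(0)$ is standard. The $(1,0)$-forms of $J$ are spanned by $\xi_i=dz_i+\sum_jA_{ij}d\bar z_j$, where $A(0)=0$, and compatibility near 0 means that $A$ is symmetric. For $\xi=\xi_n$, the equation $\bar\xi\wedge N\xi=0$ at the origin reads
\[
\partial A_{nj}/\partial\bar z_i=\partial A_{ni}/\partial\bar z_j\qquad(i<j<n).
\]
These are $(n-1)(n-2)$ independent real linear conditions on the first derivatives of $J$. So they define a submanifold of that codimension in the space of pairs (1-jet of $J$, complex line $[\xi]$). By Thom's transversality theorem, for a residual set of $J$ the solutions $(x,[\xi])$ form a compact manifold, possibly empty, of dimension
\[
2n+2(n-1)-(n-1)(n-2)=2n-(n-1)(n-4)\leq2n-4 .
\]
The set $Z_J$ is its image in $M$. \qed

\begin{lm}\label{cut}
If $J$ is non-degenerate, there are $\theta_0\in(0,1)$ and a smooth function $0\leq\chi\leq1$ with compact support in $M\setminus Z_J$, such that $\int_X\chi\,d\Vol_X\geq\frac12\Vol(X)$ whenever $\theta(X)\leq\theta_0$.
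\end{lm}
\pf Let $\chi_j$ be such cutoff functions, increasing to 1 on $M\setminus Z_J$. If the lemma fails, there are $X_j$ with $\theta(X_j)\to0$ that violate the inequality for $\chi_j$. By proposition \ref{nec}, a subsequence of $[X_j]/\Vol(X_j)$ converges to a closed positive $(1,1)$-current. Its trace satisfies $\sigma(M)=1$ and $\int\chi_j\,d\sigma\leq\frac12$ for all $j$. Hence $\sigma(Z_J)\geq\frac12$. But the bound $\sigma(B_s(x))\leq Cs^{2n-2}$ of proposition \ref{mono} forces $\sigma(Z_J)=0$. \qed

\begin{lm}\label{tube}
If $\theta(X)\leq1$ and $r$ is below a fixed constant, then $\Vol(B_r(X))\leq Cr^2\,\Vol(X)$.
\end{lm}
\pf For $x\in X$ put $v(r)=\Vol(X\cap B_r(x))>0$. For almost every $r$, the cycle $X\cap\partial B_r(x)$ has volume at most $v'(r)$. By the isoperimetric inequality \cite[4.2.10]{F}, it bounds a chain in the closed ball of mass at most $Cv'(r)^{(2n-2)/(2n-3)}$. Since $\omega^{n-1}$ is exact on the ball, (\ref{angle}) gives
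\[
v(r)\leq C\int_{X\cap B_r(x)}\omega^{n-1}\leq Cv'(r)^{(2n-2)/(2n-3)}.
\]
Hence $v(r)\geq cr^{2n-2}$. A maximal $2r$-separated subset of $X$ thus has at most $Cr^{2-2n}\Vol(X)$ points. The balls of radius $3r$ about these points cover $B_r(X)$. \qed

\begin{theorem}\label{sharp}
Let $J$ be non-degenerate. There are $\theta_0,R,c>0$ such that, if $0<\theta\leq\theta_0$, every hypersurface $X$ with $\theta(X)\leq\theta$ satisfies
\[
\Vol(B_{R\theta}(X))\geq c,\qquad\theta^2\,\Vol(X)\geq c .
\]
Consequently, for large $k$, the infimum of $\theta(X)$ over all hypersurfaces of degree $k$ lies between $c'k^{-1/2}$ and $Ck^{-1/2}$, with $c'>0$. This holds for generic compatible $J$ whenever $2n\geq10$.
\end{theorem}
\pf Consider the operator
\[
DS=\big((dS)^{1,2},\ \nabla((dS)^{0,3})\big)
\]
on real $J$-invariant 2-forms. It has order 1, since $(dS)^{0,3}$ is tensorial in $S$. Suppose that $S$ lies in the kernel of its symbol at a non-zero real covector $\xi+\bar\xi$. The first component gives $\bar\xi\wedge S=0$. As $S$ is real, this means $S=i\lambda\,\xi\wedge\bar\xi$. The second component then gives $\lambda\,N\xi\wedge\bar\xi=0$. So the symbol is injective, and $D^*D$ is elliptic, on $M\setminus Z_J$.

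Let $\chi$ and $\theta_0$ be as in lemma \ref{cut}. A parametrix for $D^*D$ gives $\chi S=PDS+ES$, where $P$ is a pseudodifferential operator on $M$ of order $-1$ and $E$ has a smooth kernel. Apply this to $S=[X]^+$. Since $d[X]^+=-d[X]^-$, taking traces gives
\begin{equation}\label{param}
\chi\,\Lambda[X]=P_1[X]^-+E_1[X]^+ .
\end{equation}
Here $P_1$ has order 1, $E_1$ has a smooth kernel, and neither depends on $X$.

For small $r$, mollifying the characteristic function of $B_{r/2}(X)$ gives a function $0\leq h\leq1$ that equals 1 on $X$, is supported in $B_r(X)$, and satisfies $|h|_{C^s}\leq Cr^{-s}$ for $0\leq s\leq2$. The operator $P_1^*$ is bounded between the Zygmund spaces $C_*^{s}\to C_*^{s-1}$ for every real $s$ \cite[Ch.~13, \S8]{T}. We use $s=\frac12$ and $s=\frac32$. They show that the Littlewood--Paley piece of $P_1^*h$ at frequency $2^j$ is bounded by
\[
Cr^{-1}\min\big((2^jr)^{1/2},(2^jr)^{-1/2}\big).
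\]
Summing over $j$ gives $|P_1^*h|\leq C/r$. Also $|E_1^*h|\leq C\,\Vol(B_r(X))$.

Now pair (\ref{param}) with $h$. By lemma \ref{cut} and $\cos\theta\geq\frac12$, the left side is at least $\frac14\Vol(X)$. By (\ref{angle}), $[X]^-$ has mass at most $C\theta\,\Vol(X)$. Dividing by $\Vol(X)$, we get
\[
\frac14\leq\frac{C\theta}r+C\,\Vol(B_r(X)).
\]
Take $r=R\theta$ with $R=8C$, after decreasing $\theta_0$ so that $R\theta_0$ is small. This gives the first inequality, and lemma \ref{tube} gives the second.

If $X$ has degree $k$ and $\theta(X)\leq\theta_0$, then $\Vol(X)\leq Ck$ by (\ref{angle}). This proves the lower bound $c'k^{-1/2}$. The upper bound is Donaldson's \cite{D1}. The last sentence is proposition \ref{generic}. \qed

\rem The skeleton $\Gamma$ of mesh $\epsilon$ in \cite{R} satisfies $\Vol(B_r(\Gamma))=O(r/\epsilon)$. Let $J$ be non-degenerate, and let $X$ be any hypersurface within distance $O(1/k\epsilon)$ of $\Gamma$. Applying the first inequality with $\theta=\max(\theta(X),1/k\epsilon)$, we find that $\theta(X)\geq c\epsilon$ once $k\epsilon^2$ is large. So for such $J$ an error of size $\epsilon$ is forced by the concentration near $\Gamma$, whatever construction is used.

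\end{document}
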